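\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
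\newcommand{\fn}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\pw}[1]{[\![#1]\!]}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\title{New vectors in the mod $p$ cohomology of Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field of degree $f$ in which $p$ is inert, and let $\rbar:G_F\to\GL_2(\overline{\F}_p)$ be modular and sufficiently generic.
We prove that the $\rbar$-part of the mod $p$ cohomology of Shimura curves has a theory of newforms at $p$.
The classes of all levels $\Gamma_1(p^n)$ are freely generated under the degeneracy maps by exactly $r\binom{2f}{f}$ new classes, where $r$ is the common multiplicity of the Serre weights.
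In particular, the multiplicity of $\rbar$ at level $p^n$ is $r\binom{2f}{f}n-c$ for a constant $c$ and all large $n$.
The proof compares two mod $p$ expansions of the Casimir operator on the tensor square of a patched module.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $f$ in which a prime $p$ is inert, and let $K$ be its completion at $p$.
Let $\F$ be a large finite field of characteristic $p$, and suppose that $\rbar:G_F\to\GL_2(\F)$ appears in the cohomology of a tower of Shimura curves whose quaternion algebra splits at $p$.
Fixing a level $U^p$ away from $p$, we obtain an admissible $\GL_2(K)$-representation
\[
\pi=\varinjlim_{U_p}\Hom_{G_F}\bigl(\rbar,H^1(X(U^pU_p)_{\overline F},\F)\bigr),
\]
which is the candidate for the mod $p$ local Langlands correspondent of $\rbar|_{G_K}$.
The multiplicity of $\rbar$ at level $U_p$ is $\dim\pi^{U_p}$.
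For generic $\rbar$ and minimal $U^p$, this is known when $U_p\subset\GL_2(\cO_K)$ contains the first principal congruence subgroup: the invariants under that subgroup form the representation $D_0$ of \cite{BP}, by \cite{HW,LMS} in the tame case and \cite{Le} in general.

We consider the classical levels of arbitrary depth.
Let $\Gamma_1(p^n)\subset\GL_2(\cO_K)$ be the group of matrices with bottom row congruent to $(0,1)$ modulo $p^n$, and let $t=\smat p001$.
The inclusion and the action of $t^{-1}$ are the two degeneracy maps from level $p^{n}$ to level $p^{n+1}$.
In an infinite-dimensional irreducible smooth complex representation, they generate the invariants of all levels from a single new vector \cite{Cas}.
We prove the following mod $p$ counterpart.

\begin{thm}[Corollary \ref{cor:main}]\label{intro:main}
Suppose that $\rbar$ and $U^p$ satisfy the Taylor--Wiles and genericity hypotheses of \S\ref{sec:global}, and let $r$ be the common multiplicity of the Serre weights in $\pi$.
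Set $N=r\binom{2f}{f}$.
There are positive integers $n_1,\dots,n_N$ and vectors $\phi_i\in\pi^{\Gamma_1(p^{n_i})}$ such that, for every $n\geq1$, the vectors
\[
t^{-k}\phi_i\qquad(1\leq i\leq N,\quad 0\leq k\leq n-n_i)
\]
form a basis of $\pi^{\Gamma_1(p^n)}$.
In particular, $\dim\pi^{\Gamma_1(p^n)}-r\binom{2f}{f}n$ is constant for large $n$.
\end{thm}

Thus one new vector in characteristic $0$ is replaced by $2,6,20,70,\dots$ new vectors in characteristic $p$, for $f=1,2,3,4,\dots$.
The number is the same whether $\rbar|_{G_K}$ is irreducible, split, or wildly ramified.
We also obtain a substitute for the Kirillov model: as a representation of $\smat{\cO_K^\times}001$,
\[
\pi\otimes_{\F[t^{\pm1}]}\F(t)\cong C^\infty(\cO_K^\times,\F(t))^{\oplus N}.
\]
We do not determine the conductors $n_i$, nor whether they depend only on $\rbar|_{G_K}$.

When $f=1$, much is known from the explicit description of $\pi$.
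Morra computed invariants of supersingular representations under congruence subgroups \cite{Mor}, Hu proved linear bounds for toric invariants \cite{Hu}, and the number $2$ is familiar as the rank of the Iwasawa module $(1-\varphi)D^{\psi=1}$ in \cite{Col}.
For arbitrary $K$, Chen and Wang treat the restriction of principal and special series to the split torus \cite{CW}.
When $f>1$, the supersingular constituents of $\pi$ have no comparable description.
The Gelfand--Kirillov dimension of $\pi$ is $f$ \cite{BH1,Wan}, its graded module for the pro-$p$ Iwahori subgroup is known \cite{BH2}, and it has finite length \cite{BH2,DLLM}.
However, the pro-$p$ part of the diagonal torus acts on this graded module with vanishing symbols, so the graded module does not control its invariants.
To our knowledge, even a linear bound for $\dim\pi^{\Gamma_1(p^n)}$ is not in the literature.

The proof uses a quotient $\tP$ of the Taylor--Wiles patched module, which is flat over a power series ring $R$ in $2f$ variables.
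There are two steps.
In Proposition \ref{prop:free} we show that, modulo $p$ and generically in $t$, the patched module becomes finite free over the Iwasawa algebra of the split torus with coefficients in $R$.
As in the Diamond--Fujiwara argument used in \cite{EGS,Le}, this is a statement about depth.
We compute the depth with a \v{C}ech complex of Laurent series on which $t$ is contracting in two of the four quadrants.

The second step is to find the rank.
The corresponding rank for a \emph{ramified} torus is $4^fr$ by \cite{BH2}.
To pass from one torus to the other, we use that the Casimir operators act on $\tP$ through analytic functions on $\mathrm{Spf}\,R$, so that the Casimir operators of the two factors of $\tP\widehat\otimes_R\tP$ agree.
We expand them in coordinates adapted to the split torus on the first factor and to the ramified torus on the second.
Comparing $p$-adic digits shows that two explicit monomial filtrations are asymptotically equal (Theorem \ref{thm:compare}).
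This result is also the input to the first step.
The ratio of the two ranks is then a ratio of volumes.
The Newton polyhedron on the split side is periodic, and its facets in one period correspond to lattice paths from $(0,0)$ to $(f,f)$, which accounts for the binomial coefficient.

In \S\ref{sec:new}, we give the formal part of the theory of new vectors and compute the volume.
In \S\ref{sec:casimir}, we compare the two filtrations.
In \S\ref{sec:patched}, we prove freeness and calculate the rank for an abstract patched module.
In \S\ref{sec:global}, we verify our axioms for Shimura curves.

\subsection{Acknowledgments}

That the Casimir operators act through Sen weights in families is due to Dospinescu, Pa\v{s}k\={u}nas, and Schraen \cite{DPS}.
The idea of extracting $2f$ relations modulo $p$ from the $f$ Casimir operators is Sorgdrager's \cite{Sor}, and \S\ref{sec:casimir} is a quantitative development of it.
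The use of the rank over a ramified torus comes from \cite{Zha,DLLM}.
The arguments with $t$ in \S\ref{sec:patched} are modelled on the study of $\varphi$ and $\psi$ in the theory of $(\varphi,\Gamma)$-modules, and the lattice paths were suggested by Newton polygons of functions on the Fargues--Fontaine curve.

\subsection{Notation}

Let $p\geq5$ and $q=p^f$, let $K/\Q_p$ be unramified of degree $f$, and let $G=\GL_2(K)$.
Let $\F\supset\F_q$ be finite and $\cO=W(\F)$, with Frobenius $\sigma$.
The embeddings $\cO_K\to\cO$ are $\iota_j=\sigma^j\iota_0$ for $j\in\Z/f$.

For $a,b\in\Z$ and $m\geq1$, set
\[
N_a=\smat1{p^a\cO_K}01,\qquad \Nb_b=\smat10{p^b\cO_K}1,\qquad T_m=\left\{\smat x00{x^{-1}}:x\in1+p^m\cO_K\right\}.
\]
Let $\mathsf e,\mathsf f,\mathsf h$ be the standard basis of $\fl=\mathfrak{sl}_2(\cO_K)$, and let $\Pi=\mathsf e+p\mathsf f$.
The Lie lattice $\fl'$ with $\cO_K$-basis $\mathsf h,\Pi\mathsf h,\Pi$ has index $q$ in $\fl$.
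Set
\[
H_m=\exp(p^m\fl)=N_mT_m\Nb_m,\quad H_m'=\exp(p^m\fl'),\quad S=\exp(\cO_K\Pi),\quad S_m=S^{p^m}.
\]
Let $C_j$ be the Casimir element $\mathsf h^2+2(\mathsf{ef}+\mathsf{fe})$ of the factor of $\fl\otimes_{\Z_p}\cO[1/p]$ indexed by $\iota_j$.

We write $J(\Gamma)$ for the augmentation ideal of a compact group $\Gamma$, and $M_\Gamma$ for coinvariants.
Pontryagin duals are denoted by $(\cdot)^\vee$, and $D(\Gamma)$ is the locally analytic distribution algebra over $\cO[1/p]$ \cite{ST}.
For good filtrations and microlocalization over complete filtered rings with Noetherian associated graded ring, we refer to \cite[Chapters II and IV]{LvO}.

\section{New vectors and a periodic Newton polyhedron}\label{sec:new}

\begin{lemma}\label{lemma:basis}
Let $V$ be an $\F[t^{\pm1}]$-module with exhaustive increasing filtrations $(V^a)_{a\in\Z}$ and $(\overline V{}^b)_{b\in\Z}$ such that $tV^a=V^{a+1}$ and $t\overline V{}^b=\overline V{}^{b-1}$.
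Suppose that $V_{a,b}=V^a\cap\overline V{}^b$ is zero when $a+b\leq0$.
Then there are subspaces $B_{a,b}$ such that
\[
tB_{a,b}=B_{a+1,b-1}\qquad\text{and}\qquad V_{a,b}=\bigoplus_{a'\leq a,\ b'\leq b}B_{a',b'}.
\]
In particular, $V$ is free over $\F[t^{\pm1}]$, and $\rank V=\sum_n\dim B_{0,n}=\dim V^a/V^{a-1}$ for every $a$.
\end{lemma}

\begin{proof}
Choose a complement $B_{0,n}$ to $V_{-1,n}+V_{0,n-1}$ in $V_{0,n}$, and let $B_{a,b}=t^aB_{0,a+b}$.
The displayed spaces span $V_{a,b}$ by induction on $a+b$.
Given a nontrivial relation $\sum\phi_{a,b}=0$, take the lexicographically largest $(a,b)$ with $\phi_{a,b}\neq0$.
Then $\phi_{a,b}$ lies in $V_{a,b}\cap(V^{a-1}+V_{a,b-1})=V_{a-1,b}+V_{a,b-1}$, a contradiction.
\end{proof}

In all our applications, the filtrations are given by the invariants under $N_a$ and $\Nb_b$.

Define $(d_k)_{k\in\Z}$ by $d_{2i}=p^i$ and $d_{2i+1}=2p^i$.
This sequence is strictly convex, and $2d_k\leq d_{k+1}$ and $d_k\leq p^{k/2}$.
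Let $y_j$ and $z_j$ be variables for $j\in\Z/f$.
We identify a monomial $y^\alpha z^\beta$, allowing real exponents, with the vector $(\alpha,\beta)\in\R^{2f}_{\geq0}$.
For $a,b\in\Z$, let
\[
\mu_{j,a,b}=y_{j-a}^{p^a}z_{j-b}^{p^b},\qquad\text{so that}\qquad\mu_{j+1,a+1,b+1}=\mu_{j,a,b}^p.
\]
Define
\[
\Delta=\{w\in\R^{2f}_{\geq0}:\langle w,\mu_{j,a,b}\rangle\geq d_{a+b}\text{ for all }j,a,b\},\qquad
\ord(\gamma)=\inf_{w\in\Delta}\langle w,\gamma\rangle.
\]
The function $\ord$ is homogeneous, concave, and nondecreasing in each coordinate.
On the region where all coordinates of $w$ are at least $\eta>0$, the inequalities with $p^{|a-b|/2}\geq\eta^{-1}$ are automatic, and the others are finite in number up to scaling.

\begin{lemma}\label{lemma:cross}
Let $\vartheta>0$, and suppose that real sequences $\lambda$ and $\lambda'$ satisfy $\lambda_a+\lambda_b'\geq\vartheta d_{a+b}$ for all $a,b\in\Z$.
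Then equality cannot hold for both $(a,b)$ and $(a',b')$ if $a<a'$ and $b>b'$.
\end{lemma}

\begin{proof}
Otherwise, adding the inequalities for $(a,b')$ and $(a',b)$ gives $d_{a+b}+d_{a'+b'}\geq d_{a+b'}+d_{a'+b}$, contrary to strict convexity.
\end{proof}

\begin{prop}\label{prop:volume}
For $\theta>0$, the region
\[
\mathcal R_\theta=\{(\alpha,\beta)\in\R_{\geq0}^{2f}:p^{-1}\leq\max_j\alpha_j<1,\ \ord(\alpha,\beta)<\theta\}
\]
is bounded and has volume $\displaystyle\frac{\theta^{2f}}{(2f)!}\binom{2f}{f}\frac{q-1}{2^f}$.
\end{prop}

\begin{proof}
If $\max\alpha_j\geq p^{-1}$ and $\max\beta_j$ is large, then $(\alpha,\beta)$ dominates some $\mu_{0,a,b}$ with $a\geq-f$ and $b$ large.
This proves boundedness.
The linear map $\tau$ taking $\mu_{j,a,b}$ to $\mu_{j,a+1,b-1}$ preserves $\ord$ and volume, and multiplies $\max\alpha_j$ by $p$.
So we must compute the volume of $\{\ord<\theta\}/\tau^\Z$, and we can assume that $\theta=1$.

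For $w\in\R^{2f}$, let $\lambda_a=p^aw(y_{-a})$ and $\lambda_b'=p^bw(z_{-b})$.
Then $\Delta$ is defined by $\lambda_a+\lambda_b'\geq d_{a+b}$, and translating $(a,b)$ by $(f,f)$ multiplies this inequality by $q$.
No coordinate vanishes on $\Delta$, since $d_k$ is unbounded.
Hence $\Delta$ is locally a polyhedron, and for $\gamma$ in the open orthant the infimum defining $\ord(\gamma)$ is attained at a vertex.

By Lemma \ref{lemma:cross}, at any $w\in\Delta$ there is for each $k$ at most one pair $(a_k,b_k)$ with sum $k$ for which equality holds.
At a vertex there are $2f$ independent equalities, so there is exactly one pair for each $k$.
By the same lemma, these pairs form a lattice path with steps $(1,0)$ and $(0,1)$, invariant under translation by $(f,f)$.
Conversely, given such a path, label its $k$-th step with $d_{k+1}-d_k$.
Let $\lambda_a$ be the sum of the labels of the horizontal steps to the left of $a$, and define $\lambda'_b$ in the same way with vertical steps.
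Since the labels increase, this defines a point of $\Delta$, with equality along the path.

The linear forms $\ell_k=\lambda_{a_k}+\lambda'_{b_k}$ satisfy $\ell_{2f}=q\ell_0$.
So replacing $(\ell_k)_{0\leq k<2f}$ by $(\ell_{k+1}-\ell_k)_{0\leq k<2f}$ multiplies the determinant by $\pm(q-1)$.
These differences are the forms $\lambda_{a+1}-\lambda_a$ for $a_0\leq a<a_0+f$ and $\lambda'_{b+1}-\lambda'_b$ for $b_0\leq b<b_0+f$.
As $a_0+b_0=0$, their determinant is $\pm(q-1)^2p^{f(f-1)}$.
Thus $|\det(\ell_k)|=(q-1)q^{f-1}$, and every path gives a vertex.

Up to measure zero, $\{\ord<1\}$ is therefore the disjoint union over all paths of the simplices spanned by $0$ and the vectors $d_k^{-1}\mu_{0,a_k,b_k}$ for $0\leq k<2f$.
Since $d_0\cdots d_{2f-1}=2^fq^{f-1}$, each has volume $(q-1)/(2^f(2f)!)$.
There are $\binom{2f}{f}$ paths modulo $\tau$, namely those through $(0,0)$.
\end{proof}

\section{The Casimir operator modulo $p$}\label{sec:casimir}

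Let $R=\cO\pw{x_1,\dots,x_{2f}}$ and $\fn=(x_1,\dots,x_{2f})$.
Let $\tP$ be a compact $R$-module with a commuting continuous action of $G$ having a central character.
Set
\[
P=\tP/p,\qquad\Omega=P^\vee,\qquad\pi=\Omega[\fn].
\]
In this section and the next, we assume the following.
\begin{enumerate}
\item[(P1)] $\tP$ is finite free over $\cO\pw{H_1}$, and $\pi^{\SL_2(\cO_K)}=0$.
\item[(P2)] $\tP$ is free of finite rank $e>0$ over $R\pw S$, and there is an integer $c$ such that $J(H_1)^{ck}P\subset(\fn+J(S))^kP$ for all $k$.
\item[(P3)] Each $C_j$ acts on $D(H_1)\otimes_{\cO\pw{H_1}}\tP$ as a power series in the $x_i$ converging on the open unit polydisc.
\end{enumerate}
By (P1), a power of $\fn$ maps $P$ into $J(H_1)P$, so such power series do act.
Since $J(H_m)\subset J(H_1)^{p^{m-1}}$ and $J(H_1)^{3fp^m}\subset J(H_{m+1})\F\pw{H_1}$ modulo $p$, there is an integer $c_0$ such that for all $k,m\geq1$,
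\begin{equation}\label{eqn:linear}
\fn^{kp^{m+c_0}}P\subset J(H_{m+1})^kP,\qquad J(H_m)^{kp^{c_0}}P\subset\fn^{kp^m}P+J(S_m)P.
\end{equation}

Let $\cT=\tP\widehat\otimes_R\tP$ and $\cG_m=H_m\times H_m'$.
Then $\cT$ is finitely generated over $\cO\pw{\cG_m}$, and it is $\cO$-flat by (P2).
By (P3), the central element $C_j\otimes1-1\otimes C_j$ kills the pure tensors in $D(\cG_m)\otimes\cT$, and hence kills this module.

\subsection{Coordinates and digits}

Let $\cB=\cO\pw{\fl\oplus\fl'}$, a commutative ring.
The map $\xi\mapsto\exp(p^m\xi)$ induces an isomorphism $(\fl\oplus\fl')/p^m\cong\cG_m/\cG_{2m}$.
Through it, $\cB$ acts on $\cT_m:=\cT_{\cG_{2m}}$.

The \emph{Artin--Hasse coordinate} of an element $g$ of a pro-$p$ group is the element $X$ of the augmentation ideal with $g=\exp(\sum_{a\geq0}p^{-a}X^{p^a})$.
The coordinate of $g^p$ is congruent to $X^p$ modulo $p$.

\begin{lemma}\label{lemma:coord}
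There is an isomorphism $\cO\pw{\cO_K}\cong\cO\pw{y_j:j\in\Z/f}$ of augmented rings under which the linear extension of $\xi\mapsto\log[\xi]$ takes the idempotent of $\cO_K\otimes_{\Z_p}\cO$ indexed by $\iota_j$ to
\[
L_j(y)=\sum_{a\geq0}p^{-a}y_{j-a}^{p^a}.
\]
A Teichm\"uller unit $\zeta$ acts by $y_j\mapsto\iota_j(\zeta)y_j$.
\end{lemma}

\begin{proof}
Let $X_i$ be the Artin--Hasse coordinates of a $\Z_p$-basis of $\cO_K$ with trace dual basis $(\beta_i)$.
The image of the idempotent is $F_j(X)=\sum_{i,a}\iota_j(\beta_i)p^{-a}X_i^{p^a}$.
Both $F_j(X)-p^{-1}F_{j-1}^\sigma(X^p)$ and $L_j(y)-p^{-1}L_{j-1}^\sigma(y^p)$ are invertible systems of integral linear forms.
By the functional equation lemma \cite[\S10.2]{Haz}, $L^{-1}\circ F$ is an integral change of variables.
For the last claim, both automorphisms multiply $L_j$ by $\iota_j(\zeta)$.
\end{proof}

We apply the lemma to the summands of $\fl$ generated by $\mathsf e,\mathsf f,\mathsf h$ and the summands of $\fl'$ generated by $\mathsf h,\Pi\mathsf h,\Pi$.
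Call the resulting six families of coordinates $y,z,h$ and $u,v,h'$, respectively.
The element $C_j\otimes1-1\otimes C_j$ is a symmetric quadratic tensor, and its image under $\log$ is
\begin{equation}\label{eqn:digits}
4L_j(y)L_j(z)+L_j(h)^2-L_j(u)^2+\frac{L_j(v)^2-L_j(h')^2}{p}=\sum_{k\geq0}\frac{Q_{j,k}-Q'_{j,k}}{p^k}.
\end{equation}
Here we collect terms by their explicit power of $p$, so that
\[
Q_{j,k}=4\sum_{a+b=k,\ a,b\geq0}\mu_{j,a,b}\qquad\text{and}\qquad Q'_{j,k}\in\Z[u,v,h,h'].
\]

Fix a rational number $0<\eta\leq1/2$.
Give $y_j$ and $z_j$ weight $\eta$, give $u_j$ weight $1/2$, and give $v_j,h_j,h_j'$ weight $1$.
Let $\fc_s\subset\cB$ be generated by the monomials of weight at least $s$.
It does not depend on the choice of coordinates on each of the six summands.
Inspection of (\ref{eqn:digits}) shows that $Q'_{j,k}\in\fc_{d_k}$, and that
\begin{equation}\label{eqn:leading}
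Q'_{j,k}\equiv
\begin{cases}
u_{j-i}^{2p^i}&\text{if }k=2i,\\
-v_{j-i}^{2p^i}&\text{if }k=2i+1
\end{cases}
\qquad\text{modulo }(h,h')+\fc_{(1+1/p)d_k}.
\end{equation}
For $B\geq1$, define an ideal
\[
\fd_s^B=\{\Phi\in\cB:\Phi\cT_m\subset(\fc_s+p^B)\cT_m\text{ for all sufficiently large }m\}.
\]
Then $\fc_s\subset\fd^B_s$ and $\fd_s^B\fd_{s'}^B\subset\fd^B_{s+s'}$.
Expanding $(\fc_s+p)^i$, we also see that
\begin{equation}\label{eqn:lift}
(\fd_s^1)^i\subset\fd^{B+1}_{(i-B)s}.
\end{equation}

\begin{lemma}\label{lemma:digits}
For each $B\geq1$, there is a constant $c$ with the following properties.
\begin{enumerate}
\item If $p^B\Phi\in\fd_s^{B+1}$, then $\Phi\in\fd^1_{s-c}$.
\item For large $k$, the element $E_{j,k}=\sum_{i\leq k}p^{k-i}(Q_{j,i}-Q'_{j,i})$ lies in $\fd^{B+1}_{\eta p^{k/2}-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $m_0\geq2/\eta$ and a $\Z_p$-basis $(\xi_i)$ of $\fl\oplus\fl'$ adapted to the six summands.
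Let $X_{i,m}$ be the Artin--Hasse coordinate of $\exp(p^m\xi_i)$, and let $X_i=X_{i,m_0}$.
Give $X_i$ the weight of its summand and give $p$ weight $\eta$.
This generates a complete ring filtration $\Fil^\bullet$ on $\cO\pw{\cG_{m_0}}$.
Group commutators are $p^{m_0}$-th powers, so $[X_i,X_l]\in\Fil^{\eta(m_0+1)}$.
The graded ring is therefore commutative and finitely generated.
In particular, $\Fil^s$ is topologically spanned by the monomials of weight at least $s$, with their factors in any prescribed order.

Let $\Fil^s\cT=\Fil^s\cdot\,\cT$.
The induced filtration on $p\cT\cong\cT$ is good, so there is a constant $c'$ such that
\begin{equation}\label{eqn:AR}
p\cT\cap\Fil^{s+c'}\cT\subset p\Fil^s\cT\qquad\text{for all }s.
\end{equation}

Let $\nu=m-m_0$.
We have $X_{i,m}^{p^B}\equiv X_i^{p^{\nu+B}}$ modulo $p^{B+1}$.
For fixed $s$ and large $m$, the kernel of $\cT\to\cT_m$ lies in $\Fil^{p^\nu s}\cT+p^{B+1}\cT$.
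Now round the exponents of monomials down to multiples of $p^B$ or $p^{\nu+B}$.
We obtain a constant $c''$, independent of $s$ and $m$, such that for large $m$ and modulo $p^{B+1}$,
\begin{equation}\label{eqn:rescale}
\begin{split}
&\text{the preimage of }\fc_{s+c''}\cT_m\text{ lies in }\Fil^{p^\nu s}\cT,\text{ and}\\
&\text{the image of }\Fil^{p^\nu(s+c'')}\cT\text{ lies in }\fc_s\cT_m.
\end{split}
\end{equation}
Part (1) follows from (\ref{eqn:AR}) and (\ref{eqn:rescale}).

For (2), write $C_j\otimes1-1\otimes C_j=\sum\gamma_{il}\xi_i\xi_l$ with $\gamma_{il}=\gamma_{li}\in p^{-1}\cO$, and set
\[
Y_k=\sum_{i,l}\sum_{a+b<k}p^{k-a-b}\gamma_{il}X_i^{p^a}X_l^{p^b}\in\cO\pw{\cG_{m_0}}.
\]
Then $Y_{k+1}-pY_k\in\Fil^{2\eta p^{k/2}}$.
For $\phi\in\cT$, the sequence $p^{-k}Y_k\phi$ tends to $0$ in $D(\cG_{m_0})\otimes\cT$.
The topology which this module induces on $\cT[1/p]$ is given by the quotient seminorms of the norms $\|\cdot\|_\rho$ of \cite[\S4]{ST}.
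Taking $\rho$ close to $1$ shows that
\[
U_s=\sum_{i\geq0}p^{-i}\Fil^{s+c'i}\cT
\]
is open.
By (\ref{eqn:AR}), $U_s\cap\cT=\Fil^s\cT$.
If $k$ is large and $s=\eta p^{k/2}$, then every term on the right of
\[
Y_k\phi=p^{k-k'}Y_{k'}\phi-\sum_{k\leq i<k'}p^{k-i-1}(Y_{i+1}-pY_i)\phi
\]
lies in $U_s$ for large $k'$.
Hence $Y_k\cT\subset\Fil^{\eta p^{k/2}}\cT$ for large $k$.

We apply this to $Y_{k+2\nu}$, where $k\geq4B+2$.
Modulo $p^{B+1}$, only its terms with $a+b\geq k+2\nu-B-1$ remain.
Those with $\min(a,b)<\nu+B$ have weight at least $p^\nu\eta p^{k/2}$.
In the others, we can replace $X_i^{p^a}X_l^{p^b}$ by $X_{i,m}^{p^{a-\nu}}X_{l,m}^{p^{b-\nu}}$.
Let $Y_k^{\cB}\in\cB$ be given by the formula for $Y_k$ in the Artin--Hasse coordinates of the $\xi_i$.
Its terms with $\min(a,b)<B$ lie in $\fc_{\eta p^{k/2}}+p^{B+1}\cB$ for the same reason.
So (\ref{eqn:rescale}) gives $Y_k^{\cB}\in\fd^{B+1}_{\eta p^{k/2}-c''}$.
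Finally, $Y_k^{\cB}$ and $E_{j,k}$ are integral, and both agree with $p^k$ times the series (\ref{eqn:digits}) in degrees less than $2p^{k/2}$.
Their difference thus lies in $\fc_{2\eta p^{k/2}}$.
\end{proof}

Let $\fb_s\subset\cO\pw{y,z}$ be the ideal generated by the products
\[
y^\alpha z^\beta\prod_i\mu_{j_i,a_i,b_i}\qquad\text{with }a_i,b_i\geq0\text{ and }\eta(|\alpha|+|\beta|)+\sum_id_{a_i+b_i}\geq s,
\]
where $|\alpha|=\sum_j\alpha_j$.
Call $\mu_{j,a,b}$ \emph{balanced} if $p^{|a-b|/2}<\eta^{-1}$.
An unbalanced $\mu_{j,a,b}$ lies in $\fc_{d_{a+b}}$ and is redundant in the definition of $\fb_s$.
The balanced ones are $p$-power powers of finitely many among them.

\begin{prop}\label{prop:bootstrap}
Let $\theta<1$.
Then $\fb_s\subset\fd^1_{\theta s}$ for large $s$, and $Q_{j,k}-Q'_{j,k}\in\fd^1_{2\theta d_k}$ for large $k$.
\end{prop}

\begin{proof}
Let $\Theta$ be the supremum of the $\theta\leq1$ such that $\mu_{j,a,b}\in\fd^1_{\theta d_{a+b}}$ whenever $a,b\geq0$ and $a+b$ is large.
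Then $\Theta\geq\eta$.
Fix $B$ with $\eta p^{B/2}>2$, and let $0<\theta<\Theta$.
A balanced monomial with $a+b$ large is a high power of another one.
So (\ref{eqn:lift}) shows that $\mu_{j,a,b}\in\fd^{B+1}_{\theta d_{a+b}}$ for large $a+b$.

By Lemma \ref{lemma:digits}(2), applied to $E_{j,k+B}$,
\[
\sum_{i=0}^Bp^{B-i}(Q_{j,k+i}-Q'_{j,k+i})\in\fd^{B+1}_{2d_k}
\]
for large $k$.
The terms with $i>0$ lie in $\fd^{B+1}_{2\theta d_k}$.
By Lemma \ref{lemma:digits}(1), and because $\theta<\Theta$ is arbitrary,
\begin{equation}\label{eqn:QQ}
Q_{j,k}-Q'_{j,k}\in\fd^1_{2\theta d_k}\qquad\text{for large }k.
\end{equation}
Both claims will follow once we show that $\Theta=1$.

Let $\theta'=\min(1,2\theta)$.
By (\ref{eqn:QQ}), we can fix a large $k$ such that $Q_{j,l}\in\fd^1_{\theta'd_l}$ for all $j$ and $l\in\{k,k+1\}$.
Choose a sufficiently divisible integer $s$, and let $I\subset\F\pw{y,z}$ be generated by these $Q_{j,l}^{s/d_l}$ together with the $y_j^{s/\eta}$ and $z_j^{s/\eta}$.
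Its preimage in $\cO\pw{y,z}$ lies in $\fd^1_{\theta's}$.

Let $\omega$ be a discrete valuation, nonnegative on $\F\pw{y,z}$, normalized so that $\omega(I)=s$.
Suppose that $\vartheta=\inf\omega(\mu_{j,a,b})/d_{a+b}$ is less than $1$.
As $\omega(y_j),\omega(z_j)\geq\eta$, the infimum is attained at a balanced monomial.
Shifting $(j,a,b)$, we can assume that $l=a+b\in\{k,k+1\}$.
By Lemma \ref{lemma:cross}, no other term of $Q_{j,l}$ attains it.
Then $\omega(Q_{j,l})=\vartheta d_l<d_l$, a contradiction.

By the valuative criterion, $\mu_{j,a,b}^{s/d_{a+b}}$ is integral over $I$ for each balanced monomial with $\min(a,b)=0$.
Its $i$-th power therefore lies in $I^{i-c}$, for a constant $c$.
This gives $\Theta\geq\theta'$.
Hence $\Theta\geq\min(1,2\Theta)$, and $\Theta=1$.
\end{proof}

\subsection{Comparison of the two tori}

Let $\fa_s\subset\F\pw{y,z}$ be generated by the monomials with $\ord\geq s$.
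Let $\fa_s'\subset\F\pw{u,v}$ be generated by the monomials of weight at least $s$.
Neither depends on $\eta$.
For integers $a,A\geq0$ and $m\geq a+A$, consider
\begin{equation}\label{eqn:N}
\cN=P_{T_mH_{m+a+A}}\otimes_RP_{S_m}.
\end{equation}
By (\ref{eqn:linear}), the first factor is killed by $\fn^{p^{m+a+A+c_0}}$, while $J(H'_{2m})P$ maps into $\fn^{p^{2m-c_0}}P_{S_m}$ for $m\geq c_0$.
For large $m$, it follows that
\[
\cN=\cT_m/(p,h_j,h_j',y_j^{p^{a+A}},z_j^{p^{a+A}})_j.
\]
In particular, $\cN$ is a $\cB$-module.

\begin{thm}\label{thm:compare}
Let $0<\varepsilon<1$ and $A\geq0$.
If $a$ is large, $s=p^a$, and $m$ is large in terms of $a$, then
\[
\fa_{(1+\varepsilon)s}\cN\subset\fa_s'\cN\subset\fa_{(1-\varepsilon)s}\cN.
\]
\end{thm}

\begin{proof}
Take $\eta\leq\varepsilon/(4fp^A)$.
Then $y^\alpha z^\beta$ kills $\cN$ if $\eta(|\alpha|+|\beta|)\geq\varepsilon s/2$.
Below, $c$ denotes constants independent of $a$ and $m$.

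Linear programming duality for the polyhedron $\Delta\cap[\eta,\infty)^{2f}$, followed by rounding finitely many exponents down, gives $\fa_{s'}\subset\fb_{s'-c}$ modulo $p$ for all $s'$.
By Proposition \ref{prop:bootstrap},
\[
\fa_{(1+\varepsilon)s}\cN\subset\fc_{(1+\varepsilon/2)s}\cN\subset\fa_s'\cN.
\]

For the other inclusion, Proposition \ref{prop:bootstrap} and (\ref{eqn:leading}) give an $i\geq1$, independent of $a$, such that for large $m$,
\[
u_j^{2p^i}\cN\subset(\fb_{p^i}+\fc_{p^i+1})\cN,\qquad v_j^{2p^i}\cN\subset(\fb_{2p^i}+\fc_{2p^i+1})\cN.
\]
Let $\fe_{s'}=\sum_l\fb_l\fa'_{s'-l}$, so that $\fc_{s'}\cN\subset\fe_{s'}\cN$.
Using the two relations to reduce all exponents of $u$ and $v$ below $2p^i$, we get
\[
\fe_{s'}\cN\subset\fb_{s'-c}\cN+\fe_{s'+1}\cN\qquad\text{for all }s'.
\]
Since $\fe_{s'}\cN=0$ for large $s'$, iteration gives $\fa_s'\cN\subset\fb_{s-c}\cN\subset\fa_{s-c-\varepsilon s/2}\cN$.
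\end{proof}

\begin{cor}\label{cor:support}
There is an integer $c_1\geq0$ such that, for all large $n$,
\[
J(N_n)J(\Nb_n)P\subset\fn^{p^{n-c_1}}P+J(T_{n-c_1})P+J(H_{n+4})P.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:compare} with $\varepsilon=1/2$, $A=f+5$, and a fixed large $a\geq c_0$.
Set $c_1=a+f+1$ and $n=m+c_1$.
On $\cN$, the product $J(N_n)J(\Nb_n)$ generates the same ideal as the $(y_iz_j)^{p^{c_1}}$.
As $(y_iz_j)^q$ is divisible by some $\mu_{0,a',b'}$ with $a',b'\geq0$, this ideal lies in $\fa_{ps}$.
By (\ref{eqn:linear}), $\fa_s'\cN\subset\fn^{p^m}\cN$.
Thus $J(N_n)J(\Nb_n)\cN\subset\fn^{p^m}\cN$.
The result follows because $P_{S_m}$ is a nonzero free $R/p$-module.
\end{proof}

\section{Patched modules and the split torus}\label{sec:patched}

Let $\bk=\F(\lambda)$, viewed as an $\F[t^{\pm1}]$-algebra by $t\mapsto\lambda$.
Let $\cW$ be the $\bk$-linear dual of $\Omega\otimes_{\F[t^{\pm1}]}\bk$.

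\begin{prop}\label{prop:free}
The module $\cW$ is finite free over $\bk\pw{x_1,\dots,x_{2f}}\pw{T_1}$.
\end{prop}

\begin{proof}
Let $P_\bk=\Hom_\F(\Omega,\bk)$ and $M=P_\bk/\fn$.
By (P2), the Koszul complex of $(x_i)$ on $P_\bk$ resolves $M$.

\emph{Step 1: three filtrations.}
Fix a large $n$ and let $\Lambda=\bk\pw{H_n}$.
A $\Z_p$-basis of $\cO_K$ gives coordinates $Y_i,U_i,Z_i$, of the form $g-1$, on $N_n,T_n,\Nb_n$.
Give the ordered monomial $Y^\alpha U^\gamma Z^\beta$ the weights
\[
w_0=|\alpha|+p|\beta|+p^{c_1+2}|\gamma|,\qquad w_1=p|\alpha|+|\beta|+p^{c_1+2}|\gamma|,\qquad w_{01}=\min(w_0,w_1).
\]
For large $n$, commutators have weight greater than $2p^{c_1+2}$.
So $w_0$ and $w_1$ define ring filtrations on $\Lambda$ with polynomial graded rings.
Their intersection is the filtration defined by $w_{01}$.
Its graded ring is commutative and finitely generated, and embeds in the product of the other two.

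For $*\in\{0,1,01\}$, filter $M$ by $\Fil^s_*\Lambda\cdot M$.
By Corollary \ref{cor:support}, for large $l$ the element $Y_i^{p^l}Z_j^{p^l}$, of weight $(p+1)p^l$, maps $M$ into $\Fil_*^{p^{l+2}}M$.
So the symbol of $Y_iZ_j$ is nilpotent on $\gr_*M$.

\emph{Step 2: localization.}
For nonempty $I,J\subset\{1,\dots,f\}$, let $\Lambda_*^{I,J}$ be the microlocalization of $(\Lambda,w_*)$ at the symbols of the $Y_iZ_j$ with $i\in I$ and $j\in J$.
It is a complete filtered ring, flat over $\Lambda$, whose graded ring is the corresponding localization.
By Step 1,
\begin{equation}\label{eqn:vanish}
\Lambda_*^{I,J}\otimes_\Lambda M=0.
\end{equation}
The map $\Lambda_{01}^{I,J}\to\Lambda_0^{I,J}\times\Lambda_1^{I,J}$ is injective on graded rings.
It follows that, for each $*$, the ring $\Lambda_*^{I,J}$ consists of the series in the monomials $Y^\alpha U^\gamma Z^\beta$ whose weights $w_*$ tend to infinity, where negative exponents are allowed exactly for $Y_i$ with $i\in I$ and $Z_j$ with $j\in J$.

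We use this description to define $\Lambda_*^{I,J}$ when $I$ or $J$ is empty.
For $*=0,1$, it is again a microlocalization.
For $*=01$, it is the preimage of $\Lambda_0^{I,J}$ in the largest of the rings $\Lambda_{01}^{I',J'}$, and hence a $\Lambda$-bimodule.

Let $\cK_*^{I,J}=(\Lambda_*^{I,J}\otimes_\Lambda P_\bk)_{T_n}$, an $R$-module.
Fix a basis $(\phi_l)$ of $P$ over $\F\pw{H_n}$.
The graded module of $\Lambda_*^{I,J}\otimes P_\bk$ is free over the symbols of the $U_i$.
So the Koszul complex of $(U_i)$ resolves $\cK_*^{I,J}$, and $\cK_*^{I,J}$ has the topological basis $Y^\alpha Z^\beta\phi_l$.
By (\ref{eqn:vanish}), the Koszul complex of $(x_i)$ on $\cK_*^{I,J}$ is acyclic when $I$ and $J$ are nonempty.

There are natural maps $\rho_0:\cK_{01}^{I,J}\to\cK_0^{I,J}$ and $\rho_1:\cK_{01}^{I,J}\to\cK_1^{I,J}$, which are the identity on basis vectors.
The element $t$ conjugates $N_{n-1}T_n\Nb_n$ to $N_nT_n\Nb_{n-1}$.
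Give the unipotent coordinates on both groups weight $1$, and give the $U_i$ weight $p^{c_1+2}$.
The resulting filtrations correspond under $t$, and restrict to $w_1$ and $w_0$ on $\Lambda$.
A good filtration on $P_\bk$ over either larger ring is good over $\Lambda$.
The microlocalizations computed over the two rings have the same graded module, and so agree.
Thus $t$ induces isomorphisms $\cK_1^{I,J}\to\cK_0^{I,J}$ which, together with their inverses, change weights by a bounded amount.
All of these maps are $R$-linear, defined over $\F$, and compatible with enlarging $I$ and $J$.
Set
\[
\delta=\rho_0-\lambda t\rho_1:\cK_{01}^{I,J}\to\cK_0^{I,J}.
\]

\emph{Step 3: the four quadrants.}
Form \v{C}ech complexes, with $\cK_*^{I,J}$ in degree $\#I+\#J$.
There is an exact sequence of complexes
\begin{equation}\label{eqn:cech}
0\to\cK_*^{\neq\emptyset,\neq\emptyset}\to\cK_*^{\bullet,\bullet}\to\cK_*^{\bullet,\emptyset}\oplus\cK_*^{\emptyset,\bullet}\to\cK_*^{\emptyset,\emptyset}\to0.
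\end{equation}
Their cohomology can be computed one monomial at a time.

The cohomology of $\cK_*^{\bullet,\emptyset}$ lies in degree $f$, and has as basis the $Y^\alpha Z^\beta\phi_l$ with all $\alpha_i<0$ and all $\beta_j\geq0$.
On these, $w_0-w_1=(p-1)(|\beta|-|\alpha|)$ is positive and tends to infinity.
So $\rho_1$ is an isomorphism on cohomology, and $\delta=t\rho_1(\kappa-\lambda)$, where $\kappa=(t\rho_1)^{-1}\rho_0$ raises the weight of all but finitely many basis vectors.
Let $\mathrm{pr}$ be the projection onto the span of the exceptions, and let $\kappa_1=\kappa(1-\mathrm{pr})$.
Then $\kappa_1-\lambda$ is invertible by a geometric series.
The finite matrix of $\mathrm{pr}(\kappa_1-\lambda)^{-1}\kappa\,\mathrm{pr}$ has entries in $\lambda^{-1}\F[\lambda^{-1}]$, so it does not have $-1$ as an eigenvalue.
Therefore $\kappa-\lambda$ is invertible, and $\delta$ is a quasi-isomorphism on $\cK^{\bullet,\emptyset}$.
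The same holds for $\cK^{\emptyset,\bullet}$, after exchanging $\rho_0$ with $t\rho_1$ and $\lambda$ with $\lambda^{-1}$.

The cohomology of $\cK_*^{\bullet,\bullet}$ lies in degree $2f$.
It consists of the finite sums of the $Y^\alpha Z^\beta\phi_l$ with all exponents negative, and so is obtained from an $\F$-vector space by extending scalars.
The map $\rho_0$ is bijective on it.
Looking at the lowest power of $\lambda$ shows that $\delta$ is injective.
Its cokernel $\cD$ has countable dimension over $\bk$.

Finally, $\cK_*^{\emptyset,\emptyset}$ is the $\bk$-dual of $\Omega^{T_n}\otimes_\F\bk$, and $\delta$ is dual to the injective map $1-\lambda t^{-1}$.
So here $\delta$ is surjective with kernel $\cW_{T_n}$.

\emph{Step 4: depth.}
Apply to (\ref{eqn:cech}) first the mapping fibre of $\delta$, and then the cohomological Koszul complex of $(x_i)$.
The first and third terms become acyclic.
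We obtain
\[
H^i(x;\cW_{T_n})\cong H^{i-2f}(x;\cD).
\]
Thus $H^i(x;\cW_{T_n})=0$ for $i<2f$, and $\cW_{T_n}/\fn$ embeds in $\cD$.
As $\cW_{T_n}/\fn$ is a dual vector space of at most countable dimension, it is finite-dimensional.
By the topological Nakayama lemma, $\cW$ is finitely generated.
The representation $\Omega$ is injective over $T_n$, and so is its localization.
Hence $(U_1,\dots,U_f,x_1,\dots,x_{2f})$ is a regular sequence on $\cW$.
The Auslander--Buchsbaum formula finishes the proof.
\end{proof}

Since $\fn$ acts locally nilpotently on $\Omega$, (P1) implies that $\Omega^{\SL_2(\cO_K)}=0$.
So Lemma \ref{lemma:basis} applies to $\cE=\Omega^{T_m}$, and we can speak of the $(a,b)$-component of a vector in $\cE$.
If $a,b\geq1$ and $a+b\geq m$, then $N_aT_m\Nb_b$ is an open subgroup of $H_1$ with invariants $\cE_{a,b}$.

\begin{lemma}\label{lemma:conductor}
There is a constant $c_2$ with the following property.
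If $k\geq m\geq3$ and $\phi\in\Omega^{T_m}$ is killed by $\fn^{p^k}$, then the $(a,b)$-component of $\phi$ vanishes whenever $a+b>2k+c_2$.
\end{lemma}

\begin{proof}
Take a nonzero component $\phi_{a,b}$ with $a+b$ maximal.
Translating by a power of $t$, we can assume that $a\leq b\leq a+1$.
Suppose that $a-2-c_1\geq k$ and that Corollary \ref{cor:support} holds for $n=a-2$.
It suffices to derive a contradiction.

Let $\phi'$ be the sum of the $(a',b')$-components with $a'\geq a-1$ and $b'\geq b-1$.
Then $\phi'\in\cE_{a+1,b+1}$ and $\phi-\phi'\in\cE^{a-2}+\overline{\cE}{}^{b-2}$.
Therefore
\[
\fn^{p^k}\phi'\subset\cE_{a-2,b+1}+\cE_{a+1,b-2}.
\]
The group $N_{a-2}T_m\Nb_{b-2}$ acts on $\cE_{a+1,b+1}$ through the abelian quotient $N_{a-2}/N_{a+1}\times\Nb_{b-2}/\Nb_{b+1}$.
Let $\fj=J(N_{a-2})J(\Nb_{b-2})$.
The vectors in $\fj\phi'$ are killed by $\fn^{p^k}$ and fixed by $T_m$ and $H_{a+2}$.
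By the dual of Corollary \ref{cor:support}, $\fj^2\phi'=0$.

So $J(N_{a-1})J(\Nb_{b-1})\subset\fj^2$ kills $\phi'$.
It kills every other component of $\phi'$, as these have $a'<a$ or $b'<b$.
Hence it kills $\phi_{a,b}$.
By (P1), $\cE_{a,b}$ is free over the group algebra of $N_{a-1}/N_a\times\Nb_{b-1}/\Nb_b$.
This forces $\phi_{a,b}\in\cE_{a-1,b}+\cE_{a,b-1}$, which is the desired contradiction.
\end{proof}

Let $\chi$ be one of the $q-1$ characters of the diagonal torus of $\GL_2(\F_q)$ compatible with the central character of $\pi$.
We let this torus act through Teichm\"uller lifts, and denote eigenspaces by a superscript.
We can now prove our main local result.

\begin{thm}\label{thm:rank}
For every such $\chi$, the $\F[t^{\pm1}]$-module $(\pi^{T_1})^\chi$ is free of rank $4^{-f}e\binom{2f}{f}$.
\end{thm}

\begin{proof}
The module is free by Lemma \ref{lemma:basis}.
Its rank $r_\chi$ is finite by Proposition \ref{prop:free}.
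Fix $0<\varepsilon<1$ and an integer $A_1$ such that $(1+2\varepsilon)(1-p^{1-A_1})\geq1+\varepsilon$.
We take $A$, then $a$, and then $m$ large.
Put $s=p^a$ and $n=m+a$.

Let $D=\dim P_{H_m}$, so that $\dim P_{H_m'}=qD$.
Consider the $R$-module $W=P_{S_mH'_{2m}}/\fa'_s$.
Counting monomials in $u$ and $v$ gives
\[
\dim W=qD\cdot\frac{2^fs^{2f}}{(2f)!}(1+o(1)),
\]
where $o(1)$ tends to $0$ as $a\to\infty$, uniformly in large $m$.
Let $\cE=\Omega^{T_m}$ and $V=\Hom_R(W,\cE)$.
By Lemma \ref{lemma:basis} and Proposition \ref{prop:free},
\begin{equation}\label{eqn:count1}
\dim(V^n/V^{n-1})^\chi=r_\chi q^{m-1}\dim W=r_\chi\,q^mD\,\frac{2^fs^{2f}}{(2f)!}(1+o(1)).
\end{equation}

We now estimate the left side using Theorem \ref{thm:compare}.
By (P2), $P_{S_m}$ is free of rank $eq^m$ over $R/p$.
So $V$ is a subspace of $\Hom_R(P_{S_m},\cE)=\cE^{\oplus eq^m}$.
The module $\cN$ of (\ref{eqn:N}) is dual to $\Hom_R(P_{S_m},\cE_{n+A,n+A})$.
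It is free of rank $eq^mD$ over $\F\pw{y,z}/(y_j^{p^As},z_j^{p^As})_j$.
A functional on $\cN$ lies in $V$ exactly when it kills $\fa_s'\cN$.
It is fixed by $N_{m+i}$ exactly when it kills all the $y_j^{p^i}\cN$.
The class in $V^n/V^{n-1}$ of such a functional is therefore given by its restriction to the span of the monomial multiples of a basis with $s/p\leq\max\alpha_j<s$.

For the lower bound, the functionals killing $\fa_{(1-\varepsilon)s}\cN$ and the $y_j^s\cN$ lie in $V^n$ by Theorem \ref{thm:compare}.
If $A$ is large, then $\mathcal R_1\subset[0,p^A)^{2f}$.
So each monomial in $s\mathcal R_{1-\varepsilon}$ contributes $eq^mD$ dimensions to $V^n/V^{n-1}$.

For the upper bound, let $\phi\in V^n$.
By (\ref{eqn:linear}), $W$ is killed by $\fn^{p^{n+c_0+1}}$.
By Lemma \ref{lemma:conductor}, the coordinates of $\phi$ have only $(a',b')$-components with $a'+b'\leq2n+2c_0+c_2+2$.
If $A\geq A_1+2c_0+c_2+2$, then $\phi$ is congruent modulo $N_{n-A_1}$-invariant vectors to some $\phi'\in\cE_{n,n+A}^{\oplus eq^m}$.
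As a functional on $\cN$, the vector $\phi'$ kills $y_j^{p^{-A_1}s}\fa_s'\cN$ for every $j$.
By Theorem \ref{thm:compare}, it kills $y_j^{p^{-A_1}s}\fa_{(1+\varepsilon)s}\cN$.

Suppose that $\alpha_j\geq s/p$ and $\ord(y^\alpha z^\beta)\geq(1+2\varepsilon)s$.
Dividing by $y_j^{p^{-A_1}s}$ leaves an exponent which dominates $(1-p^{1-A_1})(\alpha,\beta)$.
By the choice of $A_1$, it follows that $\phi'$ kills $y^\alpha z^\beta\cN$.
Thus only the monomials in $s\mathcal R_{1+2\varepsilon}$ contribute to $V^n/V^{n-1}$, each by at most $eq^mD$ dimensions.

Both bounds are equivariant for the finite torus.
The contribution of a monomial is dual to $P_{H_m}^{\oplus eq^m}$ twisted by the character of that monomial.
By Lemma \ref{lemma:coord}, the character of $y_0$ generates the group of $q-1$ characters trivial on the centre.
So the characters of the monomials in $s\mathcal R_\theta$ become equidistributed as $s\to\infty$.
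Comparing with (\ref{eqn:count1}) and letting $a\to\infty$, we find that
\[
\frac{e\,\mathrm{vol}(\mathcal R_{1-\varepsilon})}{q-1}\leq\frac{2^fr_\chi}{(2f)!}\leq\frac{e\,\mathrm{vol}(\mathcal R_{1+2\varepsilon})}{q-1}.
\]
The theorem follows from Proposition \ref{prop:volume} on letting $\varepsilon\to0$.
\end{proof}

\section{Global results}\label{sec:global}

Let $F$ be totally real of degree $f$ with $p$ inert, and let $K=F_p$.
Fix a quaternion algebra over $F$ which splits at $p$ and at exactly one infinite place, and let $X(U)$ be the associated projective Shimura curve of level $U$.
Let $\rbar:G_F\to\GL_2(\F)$ satisfy the following hypotheses from \cite[\S1.1]{BH2}:
\begin{enumerate}
\item $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible;
\item at each place not dividing $p$ where $\rbar$ or the quaternion algebra ramifies, the framed deformation ring over $\cO$ is formally smooth; and
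\item $\rbar|_{G_K}$ is $g$-generic for $g=\max(12,2f+1)$.
\end{enumerate}
In the reducible case, (3) means that the restriction to inertia is, up to twist, an extension of $1$ by $\omega_f^{\sum(r_j+1)p^j}$ with $g\leq r_j\leq p-3-g$.
In the irreducible case, it means that this restriction is, up to twist, the sum of $\omega_{2f}^{\sum(r_j+1)p^j}$ and its conjugate, with the same bounds except that those on $r_0$ are increased by $1$.
Here $\omega_f$ and $\omega_{2f}$ are fundamental characters.

Let $U^p$ be a sufficiently small level away from $p$ as in the patching construction of \cite[\S\S8.1 and 8.4]{BH1}.
Define $\pi$ as in the introduction, and suppose that $\pi\neq0$.
We use the following known results.

\begin{enumerate}
\item[(a)] There is an integer $r\geq1$ such that each Serre weight of $\rbar|_{G_K}$ occurs $r$ times in the $\GL_2(\cO_K)$-socle of $\pi$, and no other weight occurs (\cite[Theorem 1.9]{BH1}, \cite[Theorem 6.3]{Wan}).
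By (3), none of these weights is a character.

\item[(b)] There is a map $S_\infty\to R_\infty$ of power series rings over $\cO$, with $\dim R_\infty=\dim S_\infty+2f$, and an $R_\infty[G]$-module $M_\infty$ with a central character.
This module is finite free over $S_\infty\pw{H_1}$ and flat over $R_\infty$, and its fibre at the closed point is $\pi^\vee$ (\cite[\S6]{DL}, \cite[\S8.4]{BH1}, \cite[\S6]{Wan}).

\item[(c)] Let $V_\kappa=\bigotimes_j(\mathrm{Sym}^{2\kappa_j}\otimes\det^{-\kappa_j})$.
The local deformation ring at $p$ acts on $(M_\infty\otimes V_\kappa)_{H_1}$ through a reduced $\cO$-flat quotient whose characteristic $0$ points are potentially semistable, with Hodge--Tate weights at $\iota_j$ differing by $2\kappa_j+1$.
This is the usual consequence of local--global compatibility for patched modules (cf.\ \cite[Lemma 4.17]{CEG}).

\item[(d)] Let $I_1$ be the pro-$p$ Iwahori subgroup of $\SL_2(K)$, and let $\fm$ be the maximal ideal of $\F\pw{I_1}$.
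The ring $\gr_\fm\F\pw{I_1}$ is generated by upper and lower unipotent symbols $\mathsf y_j$ and $\mathsf z_j$, whose commutators are central.
Its module $\gr_\fm\pi^\vee$ is a direct sum of modules
\[
\F[\mathsf y,\mathsf z]/(\mathsf t_0,\dots,\mathsf t_{f-1}),\qquad\mathsf t_j\in\{\mathsf y_j,\mathsf z_j,\mathsf y_j\mathsf z_j\},
\]
generated in degree $0$ \cite[Theorem 2.1.2]{BH2}.
The sum of the multiplicities $\prod_j\deg\mathsf t_j$ of these summands is $4^fr$ (see the Hilbert series in \cite[\S4]{BH3}).
\end{enumerate}

\begin{prop}\label{prop:axioms}
After enlarging $\F$, there is a module $\tP$ satisfying \textup{(P1)--(P3)} with $P/\fn P=\pi^\vee$ and $e=4^fr$.
\end{prop}

\begin{proof}
By (b), $(M_\infty/p)_{H_1}$ is a Cohen--Macaulay $R_\infty/p$-module of codimension $2f$.
After enlarging $\F$, we can choose coordinates $R_\infty=\cO\pw{a_1,\dots,a_l,x_1,\dots,x_{2f}}$ such that $(a_i)$ is a system of parameters for it, and hence a regular sequence.
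Let $\tP=M_\infty/(a_i)$.
An endomorphism of a projective compact $\cO\pw{H_1}$-module which is injective modulo the maximal ideal is split injective.
So $\tP$ is finite free over $\cO\pw{H_1}$.
Together with (a), this gives (P1).

The group $S$ lies in $I_1$.
After scaling the $\mathsf z_j$, the symbols of its coordinates span the same space as the $\mathsf y_j+\mathsf z_j$.
By (d), $\gr_\fm\pi^\vee$ is free of rank $4^fr$ over $\F[\mathsf y_j+\mathsf z_j]$, with generators of degree at most $f$.
So $\pi^\vee$ is free of rank $4^fr$ over $\F\pw S$.
By flatness, $\tP$ is free of the same rank over $R\pw S$.

Now filter $P$ by giving $\fm$ weight $1$ and $\fn$ weight $3$.
The relations defining $\gr_\fm\pi^\vee$ have degree at most $2$, so they also hold in $\gr P$.
Thus $\gr P$ is a quotient of $(\gr_\fm\pi^\vee)[x_1,\dots,x_{2f}]$.
Lifting generators gives $\fm^{3k+f}P\subset(\fn+J(S))^kP$, which proves (P2).

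For (P3), we follow \cite{DPS}.
Let $c_j+1$ be the discriminant of the Sen polynomial at $\iota_j$.
It is an analytic function on the generic fibre of the local deformation space \cite{Sen}, and so gives a convergent power series in the $x_i$.
By (c), the endomorphism $C_j-c_j$ of the finite free module $D(H_1)\otimes\tP$ vanishes after tensoring over $D(H_1)$ with any $V_\kappa$.
The matrix coefficients of the $V_\kappa$ span a dense subspace of the locally analytic functions on $H_1$.
Hence $C_j-c_j=0$.
\end{proof}

For $n\geq1$, let $\Gamma_0(p^n)\subset\GL_2(\cO_K)$ be the group of matrices which are upper triangular modulo $p^n$.
We view the characters $\chi$ of \S\ref{sec:patched} as characters of $\Gamma_0(p^n)$, and write $\pi(n,\chi)$ for the corresponding eigenspace in $\pi$.

\begin{cor}\label{cor:main}
Let $N=r\binom{2f}{f}$.
\begin{enumerate}
\item For each $\chi$ compatible with the central character, there are positive integers $n_1,\dots,n_N$ and vectors $\phi_i\in\pi(n_i,\chi)$ such that the $t^{-k}\phi_i$ with $0\leq k\leq n-n_i$ form a basis of $\pi(n,\chi)$ for every $n\geq1$.
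\item With the $n_i$ attached to the character $\chi$ which is trivial on $\Gamma_1(p)$,
\[
\dim\Hom_{G_F}\bigl(\rbar,H^1(X(U^p\Gamma_1(p^n))_{\overline F},\F)\bigr)=\sum_{i=1}^{N}\max(0,n-n_i+1)
\]
for every $n\geq1$.
\item As a representation of $\smat{\cO_K^\times}001$, the space $\pi\otimes_{\F[t^{\pm1}]}\F(t)$ is a direct sum of $N$ copies of $C^\infty(\cO_K^\times,\F(t))$.
\end{enumerate}
\end{cor}

\begin{proof}
Ranks are unchanged by enlarging $\F$.
So $V=(\pi^{T_1})^\chi$ has rank $N$ by Proposition \ref{prop:axioms} and Theorem \ref{thm:rank}.
In the notation of Lemma \ref{lemma:basis},
\[
\pi(n,\chi)=V_{0,n}=\bigoplus_{l\leq n}\ \bigoplus_{k=0}^{n-l}t^{-k}B_{0,l}.
\]
Taking for the $\phi_i$ a union of bases of the $B_{0,l}$ proves (1).

Since $\Gamma_0(p^n)=\cO_K^\times\Gamma_1(p^n)$, we have $\pi(n,\chi)=\pi^{\Gamma_1(p^n)}$ for the character in (2).
As $\rbar$ is absolutely irreducible, the Hochschild--Serre spectral sequence identifies this with the space of homomorphisms in (2) (see \cite[\S4]{BDJ}).

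For (3), Proposition \ref{prop:free} shows that the dual of $\pi\otimes_{\F[t^{\pm1}]}\F(t)$ is finite free over the Iwasawa algebra of $1+p\cO_K$.
Each character of $\F_q^\times$ contributes a summand of rank $N$.
\end{proof}

\end{document}
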